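# Cylindrical contact homology in dimension three without convexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nelson proved that filtered cylindrical contact homology over ℚ is well defined, and independent of the almost complex structure, for dynamically separated contact forms on 3-manifolds. We remove all hypotheses on Conley–Zehnder indices and on $c_1(\xi)$, and assume only that the counts of rigid holomorphic planes vanish. We show that the integral chain complex itself is then independent of the almost complex structure, up to canonical filtered isomorphism. For weakly convex forms we construct functorial filtered continuation maps, so the rational homology is an invariant of the contact structure up to canonical isomorphism. The proofs use no virtual techniques and no obstruction bundle gluing.

## 1. Introduction

### 1.1 Setting

Let $\lambda$ be a contact form on a closed 3-manifold $Y$, with cooriented contact structure $\xi$ and Reeb field $R$. Write $\mathcal A(\gamma)$ for the action of a Reeb orbit, and $m(\cdot)$ for the covering multiplicity of an orbit or a curve. An orbit is *even* or *odd* according to the parity of its Conley–Zehnder index CZ. It is *bad* if it is even and its underlying simple orbit is odd, and *good* otherwise.

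Let $L\in(0,\infty]$. The form is *$L$-nondegenerate* if all orbits of action $<L$ are nondegenerate and none has action $L$. A $\lambda$-compatible almost complex structure $J$ on $\mathbb R_r\times Y$ is *generic* if all somewhere injective curves with ends of action $<L$ are Fredholm regular.

Let $C^L(\lambda)$ be the free abelian group on the good orbits of action $<L$. For such orbits put
$$\langle\partial_J\alpha,\beta\rangle=\sum_u\epsilon(u)\frac{m(\alpha)}{m(u)}\in\mathbb Z,\qquad \nu_J(c)=\sum_P\epsilon(P).$$
Here $u$ runs over the index 1 cylinders from $\alpha$ to $\beta$, and $P$ over the index 1 planes asymptotic to $c$, both modulo translation. The signs $\epsilon$ come from coherent orientations. The operator $\partial_J$ is the differential proposed in [EGH].

Call $(\lambda,J)$ **$L$-unobstructed** if $\nu_J(c)=0$ for every good $c$ of action $<L$. This is automatic if no such orbit has $\mathrm{CZ}=2$ with respect to a spanning disc.

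Call $\lambda$ **$L$-weakly convex** if every contractible orbit of action $<L$ has $\mathrm{CZ}\ge2$ with respect to every spanning disc. Requiring $\mathrm{CZ}\ge 3$ instead gives *dynamical convexity*. We omit $L$ when $L=\infty$. Dynamically separated forms, and hypertight forms (those with no contractible orbit), are dynamically convex. Dynamically convex forms are weakly convex and unobstructed.

### 1.2 Previous results

* Nelson [N, Theorems 1.20 and 3.1] proved, for dynamically separated forms, that the filtered rational homology is defined and independent of $J$. She also proved invariance within that class of forms.
* Hutchings and Nelson [HN1] proved $\partial^2=0$ for dynamically convex forms whose contractible orbits of index 3 are embedded. A footnote in [HN2] reports that embeddedness can be dropped. In [HN1, Remark 1.4(c)] they expect $\partial^2=0$ for all unobstructed weakly convex forms.
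* De Oliveira and Salomão [OS] proved $\partial^2=0$ for weakly convex forms under two assumptions. Contractible orbits of index 2 and 3 must be embedded, and equally many rigid planes must approach each index 2 orbit from its two sides. Such pairs are unobstructed (Remark 3.5).
* Invariance over ℚ is known for hypertight forms [BH, HN2, P]. For dynamically convex forms it was announced in [HN1, Theorem 1.6] and deferred to a sequel, which to my knowledge has not appeared.
* Using Pardon's virtual counts [P], Chaidez [Chai] proved invariance of rational linearized contact homology up to *non-canonical* isomorphism. He points out that the linearized cobordism maps may a priori depend on choices.
* Chanda [Chan] showed that the *integral* homology in a given free homotopy class can change with the contact form, even among hypertight forms.

### 1.3 Results

**Theorem A.** *Let $\lambda$ be any $L$-nondegenerate contact form on a closed 3-manifold.*

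*(a) For generic $J$, the curves counted by $\partial_J$ and $\nu_J$ are regular, and there are finitely many with a given positive end.*

*(b) Whether $(\lambda,J)$ is $L$-unobstructed does not depend on the generic $J$.*

*Now suppose that $\lambda$ is $L$-unobstructed.*

*(c) $\partial_J^2=0$.*

*(d) For generic $J_0,J_1$ there is a canonical isomorphism of chain complexes over $\mathbb Z$,*
$$\Theta_{10}:(C^L(\lambda),\partial_{J_0})\to(C^L(\lambda),\partial_{J_1}),\qquad \Theta_{10}\alpha=\alpha+(\text{terms of lower action}).$$
*On the chain level, $\Theta_{00}=\mathrm{id}$ and $\Theta_{21}\Theta_{10}=\Theta_{20}$. These maps commute with increasing $L$ and with rescaling $\lambda$.*

We may therefore write $CH^L(\lambda;G)$ for the homology with coefficients in any abelian group $G$. We write $\lambda_0>\lambda_1$ if $\lambda_0=f\lambda_1$ with $f>1$.

**Theorem B.**

*(a) Let $\lambda_0>\lambda_1$ be $L$-nondegenerate and $L$-weakly convex, with $\lambda_1$ $L$-unobstructed. Then $\lambda_0$ is $L$-unobstructed, and there is a canonical map*
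$$CH^L(\lambda_0;\mathbb Q)\to CH^L(\lambda_1;\mathbb Q)$$
*preserving degrees and free homotopy classes. These maps are compatible with composition, with increasing $L$, and with rescaling. If $\lambda_0=a\lambda_1$ for a constant $a$, the map is induced by the inclusion $C^{L/a}(\lambda_1)\subset C^L(\lambda_1)$.*

*(b) If one nondegenerate weakly convex form for $\xi$ is unobstructed, then all are, and their groups $CH(\lambda;\mathbb Q)$ are canonically isomorphic.*

*(c) Let $p$ be a prime and $\Gamma$ a free homotopy class that is not a $p$-th power. For the summand in class $\Gamma$, parts (a) and (b) hold over $\mathbb Z_{(p)}$ and over $\mathbb F_p$.*

**Corollary C.** *If $\xi$ admits a nondegenerate dynamically convex form, then every nondegenerate weakly convex form for $\xi$ has $\partial^2=0$ and computes the same rational homology. On the tight $S^3$ this homology is $\mathbb Q$ in each Conley–Zehnder degree $3,5,7,\dots$ and zero otherwise.*

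The corollary is immediate from Theorem B(b), using an irrational ellipsoid for $S^3$.

**What is new.** Theorem A extends Nelson's theorem to forms whose orbits have arbitrary indices, and strengthens its conclusion from rational homology to the integral complex. Part (c) contains the statement expected in [HN1, Remark 1.4(c)] and the result of [OS] quoted above. By Chanda's example, part (d) cannot be extended to changes of contact form.

Theorem B contains the invariance announced in [HN1, Theorem 1.6], extends it to weakly convex forms, and makes it functorial and filtered. The hypothesis in B(c) cannot be dropped, since Chanda's example has non-invariant 5-torsion in a class that is a fifth power.

Given the estimates of §3, one could also use [P] and [Chai] to obtain $\partial^2=0$ and non-canonical rational isomorphisms. Those works provide neither the canonical maps nor the integral and $p$-local statements. We make no claim about $\partial^2$ for obstructed forms, or about independence of $\lambda$ outside the weakly convex class.

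**Method.** Following [BO, HN2], we break the symmetry of multiple covers with domain-dependent almost complex structures. The new device is that the dependence is controlled by a parameter $w\in\mathbb C^N$ satisfying equations such as
$$w_j^{k_j}=\int z^{-k_j}f_j(u(z))\,ds\,dt,\qquad z=e^{2\pi(s+it)},$$
where the functions $f_j$ have compact support in the cobordism. The right side sees only the main cobordism component of a broken cylinder, so the construction is automatically compatible with breaking. Letting a curve select finitely many perturbations, and dividing by their number, is in the spirit of [CM].

## 2. Conventions and standard facts

We take $L<\infty$ until the end of §5. All orbits considered have action $<L$. We allow $J\partial_r$ to be any positive constant multiple of $R$. Rescaling $r$ identifies the resulting moduli spaces, so $(\lambda,J)$ and $(a\lambda,J)$ have the same curves.

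A *cobordism* $W$ is the completion of a compact exact cobordism $(W_0,\Lambda)$ with positive end $(Y_+,\lambda_+)$ and negative end $(Y_-,\lambda_-)$. Both forms are $L$-nondegenerate and carry generic structures $J_\pm$. An almost complex structure on $W$ is *admissible* if it is tamed by $d\Lambda$ and equals $J_\pm$ outside a compact set $K\subset\operatorname{int}W_0$. We take $K$ so large that its interior separates the two ends. By Stokes' theorem, the total action of the negative ends of a curve is at most the action of its positive end.

Every *curve* $v$ is connected, has genus zero, and has one positive end $\alpha$ and $n\ge0$ negative ends $\beta_i$. Thus $\chi(v)=1-n$. In trivializations extending over $v$,
$$\operatorname{ind}(v)=-\chi(v)+\mathrm{CZ}(\alpha)-\sum_i\mathrm{CZ}(\beta_i).$$
If $\gamma$ has rotation number $\theta$, then
$$\mathrm{CZ}(\gamma^d)=\lfloor d\theta\rfloor+\lceil d\theta\rceil.\tag{1}$$
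A curve $v$ is a $k$-fold cover of a somewhere injective curve $\bar v$. Let $b$ be the number of interior branch points, with multiplicity, and let $d_i$ be the local degrees at the negative ends. By Riemann–Hurwitz,
$$\chi(v)=k\chi(\bar v)-b,\qquad \sum_i(d_i-1)=k-1-b.\tag{2}$$
A *trivial cylinder* is $\mathbb R\times\gamma$, where $\gamma$ need not be simple. Any other curve is *nontrivial*.

We use the following standard results.

**(F1) Transversality** [W2, Theorems 7.2 and 8.1]. Generic $\lambda$-compatible structures form a residual set. For a residual set of admissible structures on $W$, all somewhere injective curves are regular.

**(F2) Compactness** [BEHWZ]. Curves with fixed ends, for a convergent sequence of structures, subconverge to a holomorphic building of the same total index. The same holds under neck stretching. In our exact setting there are no nodes, and the building is a tree of curves with one positive end each.

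**(F3) Orientations and gluing** [BM; P, §5; HN1, §4]. Give each end an asymptotic marker pointing to a base point on its orbit. A cylinder $u$ from $\alpha$ to $\beta$ has $m(\alpha)m(\beta)/m(u)$ markings. Moduli spaces of marked curves carry coherent orientations, and $\#$ denotes a signed count.

Let $M_1,M_2$ be finite sets of regular rigid marked curves, joined along an orbit $\gamma$. The broken curves are the pairs modulo simultaneous rotation of the two markers at $\gamma$. Each can be glued uniquely for every large neck length. The glued curves are regular and exhaust the nearby curves. Their signed number is $\pm\#M_1\#M_2/m(\gamma)$ if $\gamma$ is good, and zero if $\gamma$ is bad. The sign depends only on the type of breaking and the parities of the orbits.

**(F4) Winding numbers** [HWZ]. Let $\pi$ be the projection to $\xi$. An end on which $\pi\,dv\not\equiv0$ has a leading asymptotic eigenfunction. Its winding number $\omega$ satisfies $\omega\le\lfloor\theta\rfloor$ at a positive end and $\omega\ge\lceil\theta\rceil$ at a negative end. The same holds for nonzero kernel elements of the normal Cauchy–Riemann operator $D^N$. At an even orbit, the eigenfunctions of winding $\theta$ that decay at a positive end span a line.

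For a curve in $\mathbb R\times Y$ with $\pi\,dv\not\equiv0$, the algebraic number of zeros of $\pi\,dv$ is
$$Z(v)=\omega_\alpha-\sum_i\omega_{\beta_i}-\chi(v).$$

**(F5) Automatic transversality** [W1, Theorems 1 and 3]. A curve is regular if and only if $D^N$ is surjective. Its space of infinitesimal deformations has dimension $\dim\ker D^N$ plus twice the number of critical points. An immersed genus zero curve with $h$ even ends is regular if $\operatorname{ind}>h-2$.

As usual in Floer theory, we also use (F2) and (F3) for structures that depend on the point of the domain and on finitely many parameters. This dependence will be confined to $K$, with uniform taming and uniform derivative bounds. So the energy bounds and local estimates are unaffected, and the analysis in the cylindrical ends is unchanged.

A **cap** is a building with no negative end. A **cylindrical building** has exactly one. Its components on the path from the positive end to the negative end are its **main components**. We identify the domain of a main component with $\mathbb C^*\setminus S$, where the path enters at $\infty$ and leaves at $0$. The points of $S$ are its **extra punctures**, and a cap is attached at each.

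## 3. Index estimates

A **path structure** is an almost complex structure on $\mathbb R\times Y$ given along $\{r\}\times Y$ by a $\lambda$-compatible $J_r$. We require $J_r\partial_r=R$, and that $J_r$ be locally constant for $|r|\ge\frac12$. Constant paths are allowed.

A path structure is admissible for the cobordism $([-1,1]\times Y,e^{\varepsilon r}\lambda)$. We take $\varepsilon$ so small that $[e^{-\varepsilon}L,e^{\varepsilon}L]$ contains no period. Then both ends have the same orbits below $L$ as $\lambda$.

A path is *generic* if its endpoints are generic and all its nontrivial somewhere injective curves are regular. Any two generic structures are joined by a generic path. Indeed, the proof of [W2, Theorem 8.1] only perturbs $J|_\xi$ near an injective point where $\pi\,dv\ne0$, and here the perturbation need not even be $\mathbb R$-invariant. Curves missing $\{|r|<\frac12\}$ lie in the positive end and are already regular.

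Define the **excess** of a curve by
$$e(v)=\operatorname{ind}(v)-\chi(v)=\operatorname{ind}(v)+n-1.$$

**Lemma 3.1.** *Let $v$ be holomorphic for any path structure.*

*(a) If $v$ covers a trivial cylinder, then $e(v)\ge n-1\ge0$. If moreover $n=2$ and $e(v)=1$, then both negative ends are odd.*

*(b) Otherwise $e(\bar v)\ge0$ and $e(v)\ge e(\bar v)+2b$. If $e(v)\le1$, then $v$ is immersed. If $e(v)=0$, then all its ends are even.*

*Proof.* (a) By (1), $|\mathrm{CZ}(\gamma^{i+j})-\mathrm{CZ}(\gamma^i)-\mathrm{CZ}(\gamma^j)|\le1$, and the left side is zero if $\gamma^i$ or $\gamma^j$ is even. Hence $\operatorname{ind}(v)\ge0$, and a pair of pants with an even negative end has index 1.

(b) Locally, let $\zeta$ be the projection of $v$ along $\partial_r$ and $R$ to a transversal $\mathbb R^2$. Then $\pi\,dv$ is identified with $d\zeta$, and $\zeta_t=j\zeta_s$ for a smooth family $j(s,t)$ of complex structures. Differentiating in $s$ gives
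$$(\zeta_s)_t=j(\zeta_s)_s+j_s\zeta_s.$$
By the similarity principle, the zeros of $\pi\,dv$ are isolated and positive, even though $J$ depends on $r$. By (F4),
$$e(v)=2Z(v)+\big(\mathrm{CZ}(\alpha)-2\omega_\alpha\big)+\sum_i\big(2\omega_{\beta_i}-\mathrm{CZ}(\beta_i)\big),$$
and every term is nonnegative. This proves everything except the covering inequality.

For that, note that $Z(v)=kZ(\bar v)+b$. An end of $\bar v$ contributes $|\lfloor x\rfloor+\lceil x\rceil|$ with $x=\theta-\omega$. A $d$-fold cover of this end contributes the same expression with $dx$ in place of $x$, which is at least as large. ∎

Call an admissible structure **positive** if all its caps have index $\ge1$. By (F2) this is an open condition. There are two basic examples.

* *Path structures.* The Euler characteristic is additive, so a cap has index $1+\sum e(v)\ge1$, summed over its components. This holds for any building whose levels carry path structures.
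* *Any admissible structure on the region between $L$-weakly convex forms $\lambda_0>\lambda_1$ in the symplectization.* A cap at $c$ projects to a spanning disc in $Y$, and its index is $\mathrm{CZ}(c)-1\ge1$.

Define the **weight** of a main component by
$$\operatorname{wt}(v)=e(v)+\#\{\text{extra punctures at odd orbits}\}.$$
A cap at an odd orbit has even index. So if all caps of a cylindrical building $B$ have index $\ge1$, then
$$\operatorname{ind}(B)=\sum_{v\text{ main}}e(v)+\sum_{\text{caps }C}(\operatorname{ind}C-1)\ \ge\ \sum_{v\text{ main}}\operatorname{wt}(v).\tag{3}$$

The next lemma is essentially an observation of Hutchings; see [N, §2.3]. We include a short proof.

**Lemma 3.2.** *If $\bar v$ is a regular index 0 cylinder between even orbits in a cobordism, then its unbranched covers are regular of index 0.*

*Proof.* By (F5), $\bar v$ is immersed and its normal operator is invertible. In a trivialization of its normal bundle, both ends have the same rotation number $\theta\in\mathbb Z$. So the $k$-fold cover has index 0.

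Let $\psi\ne0$ lie in the kernel of the normal operator of the cover. Its number of zeros satisfies $0\le\omega_+-\omega_-\le k\theta-k\theta$, so $\omega_+=k\theta$. The corresponding eigenline is pulled back from $\bar v$, and is therefore fixed pointwise by each deck transformation $g$. Thus $\psi-g^*\psi$ is a kernel element with no leading term of winding $k\theta$, so it vanishes. Hence $\psi$ descends to $\bar v$, a contradiction. ∎

**Proposition 3.3.**

*(a) For a generic $\mathbb R$-invariant $J$, every nontrivial curve with a negative end has $e\ge1$. A nontrivial main component has weight $\ge1$, with equality only for a regular index 1 cylinder. A cap of index 1 is a single regular plane.*

*(b) For any path structure, main components have weight $\ge0$. For a generic path, equality holds only for regular index 0 cylinders.*

*Proof.* (a) Covers of trivial cylinders are handled by Lemma 3.1(a), which gives $e\ge1$ and weight $\ge2$ when $n\ge2$.

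Otherwise $\operatorname{ind}(\bar v)\ge1$. So $e(v)\ge\bar n+2b$, where $\bar n\ge1$ is the number of negative ends of $\bar v$. If $e(v)=1$, then $\bar n=1$ and $b=0$, so $v$ is an index 1 cylinder by (2). It is immersed and has one even end, so it is regular by (F5).

In a cap of index 1 every component has $e=0$, so the cap is a plane. The underlying simple plane has index $\ge1$, that is, $\theta\ge1$. Its $k$-fold cover therefore has index $\ge2k-1$. Hence $k=1$, and the plane is regular.

(b) The inequality is Lemma 3.1. Suppose the path is generic and $e(v)=0$. If $v$ does not cover a trivial cylinder, then $b=0$ and $0=e(\bar v)\ge\bar n-1$. So $\bar v$ is an index 0 cylinder with even ends, and Lemma 3.2 applies.

Otherwise $v$ is a trivial cylinder. Its normal operator has index 0 and equals $\partial_s+J\nabla_t$, where $\nabla$ is the symplectic connection given by the linearized Reeb flow. For $\psi$ in the kernel, Stokes' theorem gives
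$$\int|\partial_s\psi|^2=\int d\lambda(\partial_s\psi,\nabla_t\psi)=0.$$
So $\psi=0$. ∎

**Proposition 3.4.** *Suppose $W$ admits a positive structure and $(\lambda_-,J_-)$ is $L$-unobstructed. Then $(\lambda_+,J_+)$ is $L$-unobstructed.*

*Proof.* By openness, we may assume the positive structure is as in (F1). Let $c$ be a good orbit of $\lambda_+$. We may assume $c$ is even, since otherwise it bounds no index 1 plane. By positivity and the argument above, index 1 planes in $W$ asymptotic to $c$ are somewhere injective. So they form a 1-manifold.

Consider a limit building. Let $v$ be its top component, ignoring trivial cylinders in symplectization levels, and let $C_i$ be the caps below $v$. Then
$$1=1+e(v)+\sum_i(\operatorname{ind}C_i-1),$$
so $e(v)\le0$. If $v$ lies in $\mathbb R\times Y_+$, it is an index 1 plane by Proposition 3.3(a). These ends contribute $\pm\nu_{J_+}(c)$.

Suppose $v$ lies in $W$ and has a negative end. Since $c$ is good and even, its simple orbit is even, so CZ is linear on the iterates of that orbit. At the negative ends we use $\mathrm{CZ}(\gamma^d)\le d\,\mathrm{CZ}(\gamma)+d-1$. Together with (2), this gives (compare [HN1, Lemma 2.2])
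$$e(v)\ge k\,e(\bar v)+2b-(k-1-b).$$
Now $e(\bar v)=\operatorname{ind}(\bar v)+\bar n-1\ge0$, and $e(\bar v)\ge1$ would imply $e(v)\ge1$. So $\bar v$ is an index 0 cylinder, and both its ends are even. It follows that $e(v)=2b$, so $b=0$.

By Lemma 3.2, $v$ is a regular cylinder. The cap below it has index 1, so it is a regular plane in $\mathbb R\times Y_-$. By (F3) and the hypothesis, these ends contribute zero in total. Hence $\nu_{J_+}(c)=0$. ∎

**Remark 3.5.** This remark is used only for the comparison with [OS]. The normal operators of index 1 on a plane, with fixed asymptotic operator, form a connected space. Each is surjective, and by (F4) its kernel maps isomorphically to the leading eigenline. A coherent orientation therefore orients that line, and $\epsilon(P)$ records the side from which $P$ approaches its orbit. So the hypothesis of [OS] says that $\nu_J=0$.

## 4. Perturbation by moments

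Write $z=e^{2\pi(s+it)}$. In this section $u:\mathbb C^*\setminus S\to W$ has its positive end at $\infty$, and negative ends at $0$ and at the points of a finite set $S$. For $f\in C_c^\infty(\operatorname{int}K)$ and an integer $k\ge0$, define the **moment**
$$\mu_k(f,u)=\int z^{-k}f(u(z))\,ds\,dt.$$
Since $u$ is proper, the integrand has compact support. The moment is a smooth function on the usual Banach manifolds of asymptotically cylindrical maps, and
$$\mu_k(f,u(a\,\cdot))=a^k\mu_k(f,u)\qquad(a\in\mathbb C^*).\tag{4}$$

### 4.1 Two properties of moments

**Lemma 4.1.** *Suppose $u_n$ converges to a building. Let $v$ be the component in $W$ on the path from $\infty$ to $0$. Rescale the domains so that $u_n\to v$ locally smoothly. Then $\mu_k(f,u_n)\to\mu_k(f,v)$.*

*Proof.* For large $n$, small fixed discs around the negative punctures of $v$, including $0$, are mapped into the negative end. They contribute nothing.

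A small fixed disc around $\infty$ is mapped into the positive end, except on a set $B_n$. This set consists of boundedly many discs, which in the cylindrical metric shrink to the extra punctures of the higher components on the path. So the $ds\,dt$-measure of $B_n$ tends to zero. As $|z^{-k}|\le1$ on $B_n$, its contribution tends to zero.

On the remaining compact set the convergence is uniform. ∎

A list $(f_j,k_j)_{j=1}^N$ with all $k_j\ge1$ **detects** $J$ if every $J$-holomorphic $u$ as above has $\mu_{k_j}(f_j,u)\neq0$ for some $j$.

**Lemma 4.2.** *For any compact family of admissible structures, some finite list detects all of them.*

*Proof.* First fix $u$, and suppose that all its moments of order $k\ge1$ vanish. Choose $q\in\operatorname{int}K$ in the image of $u$. Its preimage is a finite set $\{z_i\}$. Take functions $f\ge0$ with supports shrinking to $q$, normalized so that $f(u)\,ds\,dt$ is a probability measure. A subsequence of these measures converges to a probability measure
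$$\sigma_q=\sum_i a_i\delta_{z_i}.$$
Then $\sum a_iz_i^{-k}=0$ for all $k\ge1$. By Vandermonde's determinant all $a_i$ vanish, a contradiction.

Now enumerate the pairs $(f,k)$, with $k\ge1$ and $f$ in a countable $C^0$-dense subset of $C_c^\infty(\operatorname{int}K)$. If no finite list works, there are curves $u_n$ whose first $n$ moments vanish. The action bound leaves finitely many possibilities for their ends. By (F2) and Lemma 4.1, we obtain a curve all of whose moments of positive order vanish. This was just excluded. ∎

### 4.2 The equations

A **datum** $\mathfrak d$ on $W$ consists of the following.

1. A list $(f_j,k_j)_{j=1}^N$ with $k_j\ge1$. We put $D=\prod_j k_j$.
2. A polynomial map $Q:\mathbb C^N\to\mathbb C^N$, with $Q_j$ homogeneous of degree $k_j$ and $Q^{-1}(0)=\{0\}$.
3. A smooth family $\mathcal J(x)$, $x\in\mathbb C^N$, of admissible structures equal to $J_\pm$ outside $K$. The closure of its image must be a compact set of positive structures. The maps $(s,t,q)\mapsto\mathcal J(zx)(q)$, for $q\in K$, must be bounded in $C^\infty$ uniformly in $x$.

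The permitted maps $Q$ form the complement of a resultant hypersurface, so they form a connected open set. They are proper by homogeneity. The datum is **detecting** if its list detects $\mathcal J(0)$. An **empty datum** has $N=0$ and is just a positive structure.

A **solution** is a pair $(u,w)$, with $w\in\mathbb C^N$ and with $u$ carrying asymptotic markers, such that
$$du+\mathcal J(zw)(u)\circ du\circ i=0,\qquad Q_j(w)=\mu_{k_j}(f_j,u)\quad(1\le j\le N).\tag{5}$$
Its index is $\operatorname{ind}(u)$. By (4), $\mathbb C^*$ acts on solutions by $(u,w)\mapsto(u(a\,\cdot),aw)$. Because of the markers the action is free, and we divide by it.

*For a detecting datum, every solution has $w\ne0$.* Indeed, if $w=0$, then $u$ is $\mathcal J(0)$-holomorphic and all its listed moments vanish.

We treat three problems together, and attach an integer $d_0$ to each.

* A single datum: $d_0=0$.
* A smooth family of data over $[0,1]$, with a fixed list and with the conditions in item 3 uniform in the parameter: $d_0=-1$.
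* A datum together with one further real equation $\mu_0(f_0,u)=\ell$, called a *level condition*: $d_0=1$.

Each is a Fredholm problem, in which the points of $S$ are free to move. The $2N$ new real unknowns balance the $2N$ new real equations, so solutions of index $d$ have expected dimension $d-d_0$.

The linearization of (5) differs by a finite rank operator from the usual one, extended by zero from $\mathbb C^N$ to $\mathbb C^N$. So the coherent orientations of (F3), together with the complex orientation of $\mathbb C^N$, orient these problems with the usual signs.

A **broken solution** is a cylindrical building whose main component in $W$ is a solution. Its other main components are $J_\pm$-holomorphic, and each of its caps is holomorphic for one structure in the closure of the image of $\mathcal J$. In particular, (3) applies to it. It is *unbroken* if it consists of just a solution with $S=\emptyset$.

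**Lemma 4.3.** *A sequence of broken solutions with fixed ends subconverges to a broken solution. The same holds for a uniformly convergent sequence of data.*

*Proof.* The structures $\mathcal J(zw_n)$ are uniformly bounded in cylindrical coordinates, whatever the $w_n$ are. So (F2) gives a limit building. A new cap arises from a disc whose cylindrical diameter tends to zero, so it is holomorphic for a single structure in the closure of the image of $\mathcal J$.

Use the $\mathbb C^*$-action to arrange that $u_n$ converges to the main component $v$ in $W$. By Lemma 4.1 the moments converge, including the one in the level condition. Hence $Q(w_n)$ is bounded, and so is $w_n$. If $w$ is a limit point, then $(v,w)$ is a solution. ∎

Call a problem **generic** if its data are detecting and all its solutions, with any number of extra punctures, are regular. For a family we also require the two endpoints to be generic.

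**Lemma 4.4.** *A problem with detecting data can be made generic by an arbitrarily small change of $Q$, $\ell$ and $\mathcal J$ that fixes $\mathcal J(0)$. For a family, endpoints that are already generic can be kept fixed.*

*Proof.* We use a Banach space of smooth perturbations of $\mathcal J$, spanned with rapidly decreasing weights by a countable dense set of perturbations compactly supported in $(\mathbb C^N\setminus0)\times\operatorname{int}K$. By the Sard–Smale theorem, it suffices to show that the universal linearization is onto at each solution.

Since $w\ne0$, varying $Q$ produces any variation of the moment equations. Varying $\ell$ does the same for the level condition. Neither affects the Cauchy–Riemann equation.

Let $\eta$ annihilate the image of the universal linearized Cauchy–Riemann operator. Since $u$ crosses $\operatorname{int}K$, there is a nonempty open set $U$ on which $du\neq0$ and $u\in\operatorname{int}K$. Since $w\ne0$, the map $z\mapsto zw$ embeds $\mathbb C^*$ in $\mathbb C^N\setminus0$. So for $z_0\in U$, a variation of $\mathcal J$ supported near $(z_0w,u(z_0))$ changes the equation only near $z_0$, and the change at $z_0$ is arbitrary. Thus $\eta=0$ on $U$, and $\eta\equiv0$ by unique continuation. ∎

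### 4.3 Counting

Let $M_d(\alpha,\beta)$ be the space of unbroken solutions of index $d$ from $\alpha$ to $\beta$. Call a problem **rigid** if every broken solution of index $\le d_0$ is unbroken and regular. Then $M_{d_0}(\alpha,\beta)$ is finite by Lemma 4.3. We define an operator $T:C^L(\lambda_+)\otimes\mathbb Q\to C^L(\lambda_-)\otimes\mathbb Q$ by
$$\langle T\alpha,\beta\rangle=\frac{\#M_{d_0}(\alpha,\beta)}{D\,m(\beta)}.\tag{6}$$
We write $T=\Phi(\mathfrak d)$ for a single datum, $T=H$ for a family, and $T=E$ for a level condition. Note that $\partial_J$ is given by the same formula with $D=1$, applied to marked index 1 cylinders modulo translation.

**Proposition 4.5.** *A generic problem is rigid. If $(\lambda_-,J_-)$ is $L$-unobstructed, then in the three cases*
$$\partial_-\Phi=\Phi\partial_+,\qquad \Phi(\mathfrak d_1)-\Phi(\mathfrak d_0)=\partial_-H+H\partial_+,\qquad \langle\partial_-E\alpha,\beta\rangle=\pm\langle E\partial_+\alpha,\beta\rangle.$$

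*Proof.* Let $v$ be the main component in $W$ of a broken solution, and let $S$ be its set of extra punctures. By regularity $\operatorname{ind}(v)\ge d_0$, so $\operatorname{wt}(v)\ge d_0+|S|$. By Proposition 3.3(a), every other nontrivial main component has weight $\ge1$. Rigidity now follows from (3).

By the same estimates, a broken solution of index $d_0+1$ is either unbroken or of one of three types:

1. an index 1 cylinder in $\mathbb R\times Y_+$, followed by an element of $M_{d_0}$;
2. an element of $M_{d_0}$, followed by an index 1 cylinder in $\mathbb R\times Y_-$;
3. a solution of index $d_0$ with one extra puncture, capped by an index 1 plane in $\mathbb R\times Y_-$.

All the pieces are regular and isolated. By Lemma 4.3 there are finitely many such configurations.

We check that the gluing theorem (F3) applies to (5). In each configuration only $v$ meets $K$, and $v^{-1}(K)$ lies in the interior of a compact subset $\Omega$ of its domain. The coordinate $z$ of $v$ extends to a global coordinate on the glued cylinder. For long necks, pregluing leaves $v|_\Omega$ unchanged, and maps near the preglued one send the complement of $\Omega$ outside $K$.

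So the domain dependence and the moments involve only the restriction to $\Omega$. The preglued map satisfies the finite-dimensional equations exactly, and these equations do not depend on the neck length. The approximate right inverse and the quadratic estimate are therefore the usual ones. Hence each configuration is the limit of exactly one end of the 1-manifold $M_{d_0+1}(\alpha,\beta)$.

Consider the ends of type 3 with extra puncture at an orbit $c$. They contribute zero if $c$ is bad, and a multiple of $\nu_{J_-}(c)=0$ if $c$ is good. After division by $D\,m(\beta)$, types 1 and 2 contribute $\langle T\partial_+\alpha,\beta\rangle$ and $\langle\partial_-T\alpha,\beta\rangle$, with the usual signs. For a family there are also the boundary points over $0$ and $1$. The total signed count is zero. ∎

A **stabilization** of a datum appends pairs $(f'_j,k'_j)$ to the list, with new variables $w'_j$ and with $Q'_j(w')=(w'_j)^{k'_j}$. The family $\mathcal J$ is taken independent of the new variables. By Lemma 4.2, every datum has a detecting stabilization.

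**Lemma 4.6.** *Take a rigid datum, with or without a level condition, and a detecting stabilization of it. Every sufficiently small generic perturbation of the stabilization has the same operator (6) as the original datum.*

*Proof.* The broken solutions of index $d_0$ of the stabilization are the pairs $(y_0,w')$, where $y_0$ is an original solution and $Q'(w')$ equals its vector of new moments $\mu'(y_0)$. There are finitely many such pairs.

In a local slice for the $\mathbb C^*$-action near $y_0$, the equations have the form
$$F(y)=0,\qquad Q'(w')-\mu'(y)=0,$$
where $dF(y_0)$ is invertible. The total local degree of the zeros over $y_0$ is therefore $\epsilon(y_0)\deg Q'=\epsilon(y_0)\prod_j k_j'$.

By Lemma 4.3, all solutions of index $d_0$ of a small perturbation lie near these zeros, and their signed count is this degree. So the numerator and the denominator of (6) are multiplied by the same factor. ∎

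**Proposition 4.7.** *Let $(\lambda_-,J_-)$ be $L$-unobstructed, and let $\mathfrak d_0,\mathfrak d_1$ be rigid data.*

*(a) $\partial_-\Phi(\mathfrak d_0)=\Phi(\mathfrak d_0)\partial_+$.*

*(b) If $\mathcal J_0(0)$ and $\mathcal J_1(0)$ are joined by a path $J^\tau$ of positive structures, then $\Phi(\mathfrak d_1)-\Phi(\mathfrak d_0)=\partial_-H+H\partial_+$ for some $H$.*

*(c) If moreover both data are empty and every $J^\tau$ is a path structure, then $\Phi(\mathfrak d_0)=\Phi(\mathfrak d_1)$.*

*Proof.* Part (a) follows from Lemmas 4.4 and 4.6 and Proposition 4.5.

For (b), choose a list that contains both given lists and detects every $J^\tau$. Reordering a list changes no signs, because the variables are complex. By Lemma 4.6, we may assume that both data are generic and have this list. Join them through the families $\mathcal J_0(\sigma x)$ with $\sigma$ going from 1 to 0, then the constant families $J^\tau$, then $\mathcal J_1(\sigma x)$ with $\sigma$ going from 0 to 1. Join $Q_0$ to $Q_1$ through permitted maps. This is a family of detecting data, so Lemma 4.4 and Proposition 4.5 apply.

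In (c), we can take this family to be an arbitrarily small perturbation of a stabilization of the family $J^\tau$. By (3) and Proposition 3.3(b), the unperturbed family has no broken solution of index $-1$. By Lemma 4.3, neither has a small perturbation. So $H=0$. ∎

### 4.4 Composition

Let the negative end of $W_1$ be the positive end of $W_2$, and glue them with a neck of length $\rho$. Compressing the neck into a collar identifies the result with the composite cobordism, and the glued structures are admissible.

Given data $\mathfrak d_i$ on $W_i$, define $\mathfrak d_\rho$ as follows. Concatenate the lists and put $Q=Q^1\oplus Q^2$. Let $\mathcal J(x^1,x^2)$ equal $\mathcal J_i(x^i)$ on $W_i$.

**Proposition 4.8.** *Assume one of the following.*

*(i) The $\mathfrak d_i$ are empty data given by generic paths.*

*(ii) The $\mathfrak d_i$ are generic data on the regions between $L$-weakly convex forms $\lambda_0>\lambda_1>\lambda_2$.*

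*Then for large $\rho$ the datum $\mathfrak d_\rho$ is rigid, and $\Phi(\mathfrak d_\rho)=\Phi(\mathfrak d_2)\Phi(\mathfrak d_1)$.*

*Proof.* By the two examples in §3, all caps have index $\ge1$, both for finite $\rho$ and in the stretched limit. In particular $\mathfrak d_\rho$ is a datum.

Take broken solutions of index $\le0$ with $\rho\to\infty$. A limit building has one main component $v_i$ in each $W_i$. Normalize the domains to converge to $v_i$. The proof of Lemma 4.1 applies to the moments supported in $W_i$. So $w^i$ subconverges in this normalization, and $v_i$ is a solution for $\mathfrak d_i$.

Each $v_i$ has weight $\ge0$, with equality only for a regular solution without extra punctures. This is Proposition 3.3(b) in case (i), and genericity in case (ii). By (3) and Proposition 3.3(a), the limit consists only of $v_1$ and $v_2$, both regular of index 0. In particular, the given solutions are unbroken for large $\rho$.

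Conversely, each such broken pair glues to a unique regular solution for each large $\rho$, as in Proposition 4.5. Explicitly, if the two domain coordinates are related by $z_1=az_2$, then in the coordinate $z_1$ the preglued parameter is $(w^1,a^{-1}w^2)$. By (4), the equations on the $i$-th piece, written in its own coordinate, are exactly those of $\mathfrak d_i$.

Since $D=D_1D_2$, the formula follows from (F3) and (6). ∎

## 5. Proofs of the theorems

### Theorem A(a) and (b)

By (3) and Proposition 3.3(a), a cylindrical building of index 1 in $\mathbb R\times Y$ is a single regular cylinder, and a cap of index 1 is a single regular plane. By (F2), the moduli spaces modulo translation are compact and discrete. This proves (a).

For (b), apply Proposition 3.4 to path structures from $J_0$ to $J_1$ and from $J_1$ to $J_0$.

### Theorem A(c)

Fix a good orbit $\alpha$. Regard $(\mathbb R\times Y,J)$ as a cobordism with the empty datum. Let $f_0=f_0(r)$ be supported in $(-\frac12,\frac12)$, with $\int f_0\,dr=1$. On the trivial cylinder over $\gamma$ we have $r=\mathcal A(\gamma)s+\text{const}$, so
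$$\mu_0(f_0,\mathbb R\times\gamma)=1/\mathcal A(\gamma).$$

For an index 1 cylinder $u$ from $\gamma_+$ to $\gamma_-$, let $h_u(c)$ be the moment $\mu_0$ of its translate by $c\in\mathbb R$. By Lemma 4.1,
$$h_u(-\infty)=1/\mathcal A(\gamma_+),\qquad h_u(+\infty)=1/\mathcal A(\gamma_-).$$

Choose $0<a<\mathcal A(\alpha)$ such that $[a,\mathcal A(\alpha))$ contains no period, and such that $1/a$ is a regular value of the finitely many functions $h_u$. Impose the level condition $\mu_0(f_0,u)=1/a$.

No trivial cylinder satisfies this condition. So by (3) and Proposition 3.3(a), a broken solution of index $\le1$ is a single index 1 cylinder. It is regular by the choice of $a$. Hence the problem is rigid.

The signed number of solutions of $h_u=1/a$ is 1 if $\mathcal A(\gamma_-)<a<\mathcal A(\gamma_+)$, and 0 otherwise. Nontrivial cylinders strictly decrease action. Therefore
$$E\alpha=\pm\partial\alpha,\qquad E\gamma=0\quad\text{whenever }\mathcal A(\gamma)<\mathcal A(\alpha),$$
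with a single overall sign in the first formula. In particular $E\partial\alpha=0$.

By Lemma 4.6, a small generic perturbation of a detecting stabilization has the same operator $E$. Proposition 4.5 then gives, for every good $\beta$,
$$\langle\partial^2\alpha,\beta\rangle=\pm\langle\partial E\alpha,\beta\rangle=\pm\langle E\partial\alpha,\beta\rangle=0.$$

### Theorem A(d)

Choose a generic path with positive end $J_0$ and negative end $J_1$. By (3) and Proposition 3.3, its empty datum is rigid. Let $\Theta_{10}$ be its operator:
$$\langle\Theta_{10}\alpha,\beta\rangle=\sum_{\operatorname{ind}u=0}\epsilon(u)\frac{m(\alpha)}{m(u)}.$$
The sum is over unmarked cylinders, and each term is an integer.

By Proposition 4.7(a), $\Theta_{10}$ is a chain map over ℚ, and hence over $\mathbb Z$. The space of paths with given endpoints is connected. So by Proposition 4.7(c), $\Theta_{10}$ does not depend on the path.

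For a path structure $u^*d\lambda\ge0$, and for a cylinder it vanishes identically only if the cylinder is trivial. Choose the coherent orientations continuously over the contractible space of compatible structures. Then the trivial cylinder over $\alpha$ contributes $\alpha$, and all other terms have lower action. So $\Theta_{10}$ is unipotent, and is invertible over $\mathbb Z$.

The constant path gives $\Theta_{00}=\mathrm{id}$. Propositions 4.8(i) and 4.7(c) give $\Theta_{21}\Theta_{10}=\Theta_{20}$. The matrix entries depend neither on $L$ nor on the scale of $\lambda$. ∎

### Theorem B(a)

Let $W$ be the completion of the region between $\lambda_1$ and $\lambda_0$. All admissible structures on $W$ are positive, and they form a connected space. By Proposition 3.4, $\lambda_0$ is $L$-unobstructed.

By Proposition 4.7, a generic datum defines a chain map whose homotopy class is independent of the datum. Proposition 4.8(ii) gives the composition law. A generic datum for $L'>L$ is also one for $L$, and rescaling both forms changes no equation. So the maps are compatible with increasing $L$ and with rescaling.

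If $\lambda_0=a\lambda_1$, then after reparametrizing $r$ we may use the empty datum of a generic path. The map is then $\Theta$ followed by the inclusion.

It remains to check compatibility with the identifications $\Theta$. Let $J_0,J_0'$ be generic for $\lambda_0$. Take $a>1$ such that $[L/a,L]$ contains no period of $\lambda_0$. Factor the map from $(a\lambda_0,J_0)$ to $(\lambda_1,J_1)$ once through $(\lambda_0,J_0)$ and once through $(\lambda_0,J_0')$. The first factors are $\mathrm{id}$ and $\Theta$ respectively, so the second factors differ by $\Theta$. The negative end is treated in the same way.

### The case $L=\infty$, and Theorem B(b)

For nondegenerate forms, take finite values of $L$ tending to infinity and avoiding the periods. The operators $\partial$ and $\Theta$ are compatible with increasing $L$, and so are the maps on homology just constructed. Homology commutes with direct limits. This proves Theorems A and B(a) for $L=\infty$.

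Now let $\lambda_0,\lambda_1$ be nondegenerate weakly convex forms for $\xi$, with $\lambda_1$ unobstructed. Choose a constant $a$ with $a\lambda_0>\lambda_1$. By (a), $\lambda_0$ is unobstructed, and we obtain a map
$$CH(\lambda_0;\mathbb Q)=CH(a\lambda_0;\mathbb Q)\to CH(\lambda_1;\mathbb Q).$$
For $L=\infty$, the map between proportional forms is the identity. By the composition law, the displayed map is therefore independent of $a$. These maps compose correctly, and they equal the identity when $\lambda_0=\lambda_1$. So they are isomorphisms.

### Theorem B(c)

Every orbit in class $\Gamma$ has multiplicity prime to $p$. By (6), it therefore suffices to run §4 in class $\Gamma$ using only orders $k_j$ prime to $p$. All chain maps and homotopies then have entries in $\mathbb Z_{(p)}$, and can also be reduced modulo $p$.

We need Lemma 4.2 with such orders, but only for curves whose ends at $0$ and $\infty$ lie in $\Gamma$ and whose other ends are contractible. These conditions pass to the main component of a limit. So the compactness step of that lemma is unchanged, and it remains to treat a single curve $u$.

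Suppose all moments of $u$ of order prime to $p$ vanish, and let $\zeta=e^{2\pi i/p}$. The measure $\sigma_q$ and its rotation by $\zeta$ then have the same integral against $z^{-k}$ for every $k\ge1$. For $p\mid k$ this is automatic, and otherwise both integrals are zero. By Vandermonde's determinant, the two measures coincide.

So for every $q\in\operatorname{int}K$ in the image of $u$, there is a point $z$ with $u(\zeta z)=u(z)=q$. There are uncountably many such $q$, so unique continuation gives $u(\zeta z)\equiv u(z)$. The positive end of $u$ is then a $p$-fold cover, and $\Gamma$ is a $p$-th power. This contradicts the hypothesis. ∎
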